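\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\PH}{\mathbb{P}\mathcal{H}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}

\begin{document}
\title[Rigidity of strata]{Rigidity of strata of abelian differentials and of quotients of their fundamental groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a non-hyperelliptic stratum of abelian differentials of genus at least seven is determined by the complex structure of any finite cover of its projectivization. This is the analogue for strata of Royden's theorem. Using the Abel--Jacobi map, we deduce that the stratum is determined by the commensurability class of the image of its fundamental group in the mapping class group.
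\end{abstract}
\maketitle

\section{Introduction}

Kontsevich and Zorich \cite{KZ1} predicted that the fundamental group of a stratum of abelian differentials is, up to finite index, a mapping class group. The prediction was recently refuted for principal strata in \cite{CHQY}, and one would like to know what these groups do say about the strata. In this paper we show that the quotient group which records the motion of the surface and its zeroes determines the stratum, even when it is known only abstractly and up to finite index. We first prove that a stratum can be recovered from any of its finite covers, and we then turn isomorphisms of groups into biholomorphisms of covers.

To be precise, let $\mu=(m_1,\dots,m_n)$ be a partition of $2g-2$. Let $\PH(\mu)$ be the moduli space of pairs $(C,[\omega])$, where $C$ has genus $g$ and $\omega$ is a holomorphic one-form with zeroes of orders $m_i$, taken up to scale. By a \emph{stratum} we always mean a connected component of some $\PH(\mu)$, regarded as an orbifold. A \emph{cover} is a connected complex manifold with a finite unramified orbifold covering map. Royden \cite{R} proved that the automorphisms of Teichm\"uller space are mapping classes, and we prove the following analogue.

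\begin{theorem}\label{thm:royden}
Let $X$ and $Y$ be strata of genus at least $7$, with $X$ not hyperelliptic. If a complex manifold $V$ is a cover of both, then $X=Y$ and the two covering maps are isomorphic.
\end{theorem}

Thus the complex structure of $V$ alone determines the curves and differentials that it parametrizes. In particular $X$ has no nontrivial automorphism. Hyperelliptic strata must be excluded: they share a cover with some $\M_{0,k}$, and permuting the $k$ points produces new covering maps.

Viewing the zeroes as marked points gives maps
\begin{equation}\label{eq:aj}
X\longrightarrow \M_{g,n}\stackrel{AJ}{\longrightarrow}\Pic^{2g-2},
\end{equation}
where $AJ$ sends a pointed curve to the class of $\sum m_ip_i$. The first map induces the monodromy $\rho_X:\pi_1(X)\to \Mod(S,Z)$, where $S$ is the underlying surface and $Z$ is the set of zeroes. We write $G_X$ for its image. Walker \cite{W} used the analogue of (\ref{eq:aj}) to compute such quotient groups for a family of strata of quadratic differentials. For non-hyperelliptic $X$ of genus at least $5$, Calderon and Salter \cite{CS} proved that $G_X$ is the stabilizer of the \emph{framing} $\phi_X$, which is the homotopy class of the horizontal vector field on $S\setminus Z$.

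\begin{theorem}\label{thm:groups}
Let $X$ and $Y$ be non-hyperelliptic strata of genus at least $7$.
\begin{enumerate}
\item Any isomorphism from a finite index subgroup of $G_X$ to a finite index subgroup of $G_Y$ is conjugation by a homeomorphism, possibly orientation reversing, that carries $\phi_X$ to $\phi_Y$. If there is such an isomorphism, then $X=Y$.
\item If $\rho_Y$ is injective and $\pi_1(X)$ is commensurable with $\pi_1(Y)$, then $X=Y$.
\end{enumerate}
\end{theorem}

The kernel of the monodromy is nontrivial for some strata of low genus \cite{G}. Salter \cite{S} proved that it is trivial for strata with sufficiently many simple zeroes, including the principal stratum when $g\ge 7$. By (2), each of his strata is distinguished by its fundamental group from all other non-hyperelliptic strata in our range. Part (1) is the analogue of Ivanov's theorem \cite{I} on commensurators of mapping class groups.

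Several ideas in the proofs come from earlier work. Chen \cite{C} related the vanishing of the tautological class of a stratum to the nonvarying phenomenon of \cite{CM}, and Chen and Larson \cite{CL} prove nonvanishing results when there are many simple zeroes. M\"oller \cite{M} characterized Teichm\"uller curves by equality in a curvature inequality. Zhang \cite{Z} classified quasidiagonals in products of strata, and Section \ref{sec:rec} treats directly the case that we need. The main new step is to recognize, from the complex structure alone, the boundary divisors along which a cylinder becomes infinitely long. Theorem \ref{thm:groups} also uses harmonic maps constructed in the preprint \cite{DM2} of Daskalopoulos and Mese; Theorem \ref{thm:royden} does not.

The paper is organized as follows. Section \ref{sec:pre} collects the results we quote. In Section \ref{sec:can} we show that the canonical class of a non-hyperelliptic stratum is nonzero, and in Section \ref{sec:bd} we use this to recognize the horizontal boundary. In Section \ref{sec:gl} we recover the action of $\GL_2^+(\R)$. Theorems \ref{thm:royden} and \ref{thm:groups} are proved in Sections \ref{sec:rec} and \ref{sec:aj}, respectively. Section \ref{sec:con} computes the commensurator of $G_X$ and describes what remains open.

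\section{Preliminary Definitions}\label{sec:pre}

Two orbifolds are \emph{virtually isomorphic} if they have a common cover. Divisor classes are taken in $\Pic\otimes\Q$, so a class vanishes if and only if it vanishes on a cover. Marked points can always be labelled after passing to a cover.

We now allow some $m_i$ to be zero, which marks a regular point. Such strata play only an auxiliary role, and $X$ and $Y$ never have marked regular points. For a stratum $T$, let $L$ be the tautological line bundle with fiber $\C\omega$, let $\xi$ be its class, and let $L^\times$ be the complement of its zero section. The class $[\omega]\in H^1(S,Z;\C)$ gives local \emph{period coordinates} on $L^\times$, which has dimension $N=2g+n-1$. The transition maps lie in $\GL_N(\Z)$, so
\begin{equation}\label{eq:K}
K_T=N\xi .
\end{equation}
A stratum is \emph{hyperelliptic} if all of its curves are.

\begin{theorem}[Kontsevich--Zorich \cite{KZ2}, Boissy \cite{B}]\label{thm:comp}
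Let $g\ge5$. The space $\PH(\mu)$ has a hyperelliptic component if and only if the nonzero entries of $\mu$ are $(2g-2)$ or $(g-1,g-1)$. It has two other components, distinguished by spin parity, if every $m_i$ is even, and one other component otherwise. The same holds for differentials of genus $g-1$ with zeroes $\mu$ and two simple poles, where parity is computed after gluing the two infinite cylinders together.
\end{theorem}

A hyperelliptic stratum without marked regular points is virtually isomorphic to some $\M_{0,k}$, so $\xi=0$ on it by (\ref{eq:K}). Pulling back, $\xi=0$ and $K=0$ on every hyperelliptic stratum.

We use the multi-scale compactification. Its construction is in \cite{BCGGM}, and parts (2)--(4) below are contained in \cite[Section 4, Theorems 1.1 and 7.1]{CMZ}.

\begin{theorem}[Bainbridge--Chen--Gendron--Grushevsky--M\"oller, Costantini--M\"oller--Zachhuber]\label{thm:ms}
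A stratum $T$ is the complement of a normal crossing divisor $\partial$ in a smooth proper Deligne--Mumford stack $\ov T$, which carries a family of stable pointed curves and an extension of $L$. For a component $D$ of $\partial$, let $D^\circ$ be the set of points of $D$ at which $\partial$ is smooth. There are two kinds of component. If $D$ is \emph{horizontal}, the curves over $D^\circ$ are irreducible with one node, where the differential has simple poles. If $D$ is \emph{vertical}, they have a top level carrying holomorphic differentials and a bottom level carrying meromorphic ones, and every node joins the two levels. Moreover:
\begin{enumerate}
\item A twisted differential satisfying the global residue condition, with any choice of prong matchings, is a boundary point of a stratum. The condition is automatic if there are two levels and the top level is connected.
\item If $D$ is vertical, then $D^\circ$ is virtually isomorphic to a component of $B^\top\times B^\perp$. Here $B^\top$ and $B^\perp$ parametrize the differentials on each level up to a common scalar, subject on the bottom level to the global residue condition. The same holds for boundary strata that also have a horizontal node on the bottom level.
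\item Off the vertical divisors, $L$ is a subbundle of the Hodge bundle and $K_{\ov T}+\partial=N\xi$.
\item If $D$ is vertical, there is $\ell>0$ with the following property. For any complete curve $\ov B\to D$ along which the bottom level is constant and the top level acquires only horizontal nodes, $\ell\, D\cdot\ov B=-\xi\cdot\ov B$.
\end{enumerate}
\end{theorem}

The $\GL_2^+(\R)$ orbits in $L^\times$ project to the \emph{leaves} of a foliation of $T$. Leaves are Teichm\"uller discs, and closed leaves are \emph{Teichm\"uller curves}. Every cover of $T$ has a dense leaf, by the ergodicity theorem of Masur and Veech. Teichm\"uller curves are dense as well, since square-tiled surfaces are.

\begin{theorem}[see \cite{CM,EKZ}]\label{thm:tc}
The closure $\ov B$ of a Teichm\"uller curve misses the vertical divisors, and $\xi\cdot\ov B>0$. If $\delta$ is the horizontal boundary and $\Lambda$ is the sum of the nonnegative Lyapunov exponents of $B$, then
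\[
\frac{\delta\cdot\ov B}{\xi\cdot\ov B}=12\Lambda-\sum_i\frac{m_i(m_i+2)}{m_i+1}.
\]
In $\PH(1,1,1,1)$ the Eierlegende Wollmilchsau has $\Lambda=1$, and the Teichm\"uller curves in the hyperelliptic locus have $\Lambda=2$.
\end{theorem}

Finally we need three facts about holomorphic families of curves. The first is in \cite{JK,dJO,Mo}, the second in \cite{IS,AAS,ChS}, and the third in \cite{R,EKK}.

\begin{theorem}\label{thm:fam}
Let $B$ be a connected smooth quasi-projective variety.
\begin{enumerate}
\item A holomorphic orbifold map $B\to\M_{g,n}$ is algebraic. Near any boundary point of a normal crossing compactification, the family extends to a stable family after a finite base change branched only along the boundary.
\item Two nonconstant maps from the universal cover of $B$ to $\T_{g,n}$, each holomorphic or antiholomorphic, that are equivariant for the same homomorphism are equal.
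\item A holomorphic map from the disc to $\T_{g,n}$ does not increase length, from the Poincar\'e metric to the Teichm\"uller metric. If it preserves the length of a nonzero tangent vector, it is a Teichm\"uller disc. In particular, holomorphic orbifold maps $\C^*\to\M_{g,n}$ are constant.
\end{enumerate}
\end{theorem}

By (1), a common cover of two strata receives the same algebraic structure from both.

\section{The canonical class of a stratum}\label{sec:can}

In this section we find an invariant that separates horizontal divisors from most strata.

\begin{lemma}\label{lem:hor}
If $D$ is a horizontal divisor of any stratum, then $K_{D^\circ}=0$. A non-hyperelliptic stratum of genus at least $5$ has exactly one horizontal divisor.
\end{lemma}

\begin{proof}
By adjunction and Theorem \ref{thm:ms}(3), $K_{D^\circ}=N\xi$. The square of the residue at the node trivializes $L^2$ on $D^\circ$, so this class vanishes.

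Horizontal divisors correspond to components of the space of differentials with two simple poles. Smoothing the node preserves parity, and it takes the hyperelliptic component into the hyperelliptic stratum. Theorem \ref{thm:comp} therefore gives at most one horizontal divisor in each non-hyperelliptic stratum. One is obtained by stretching a cylinder.
\end{proof}

We will repeatedly use the fact that, in a stable limit of hyperelliptic curves, every component of genus at least $2$ is hyperelliptic.

\begin{lemma}\label{lem:three}
Every non-hyperelliptic stratum $T$ of genus $h\ge6$ has a vertical divisor whose top level is $\PH(1,1,1,1)$.
\end{lemma}

\begin{proof}
Let $\mu$ be the signature of $T$. For the bottom level take a differential of genus $h-6$ with zeroes $\mu$ and four triple poles. Attach the poles to the four zeroes of a differential on a non-hyperelliptic curve of genus $3$. The resulting curve has genus $h$, and by Theorem \ref{thm:ms}(1) it lies in the boundary of a non-hyperelliptic component of $\PH(\mu)$.

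If some $m_i$ is odd, this component is $T$. Otherwise we must realize both parities. The vanishing cycle $\gamma$ of a node has winding number $\pm2$, so the spin quadratic form $q$ of the smoothed surface has $q(\gamma)=1$. Turning the prong matching at that node by one step replaces $q$ by $q+\langle\gamma,\cdot\rangle$. This changes the Arf invariant by $q(\gamma)=1$.
\end{proof}

\begin{prop}\label{prp:K}
A stratum $T$ of genus at least $6$ has $K_T=0$ if and only if it is hyperelliptic.
\end{prop}

\begin{proof}
One direction was noted in Section \ref{sec:pre}. Suppose that $T$ is not hyperelliptic and $K_T=0$. By (\ref{eq:K}) and Lemma \ref{lem:hor}, on $\ov T$ we can write
\[
\xi=b\,\delta+\sum_{D\text{ vertical}}b_D\,D,\qquad b,\,b_D\in\Q .
\]
Let $D$ be the divisor of Lemma \ref{lem:three}, and let $B$ be a Teichm\"uller curve in $\PH(1,1,1,1)$. After replacing $B$ by a cover, we can attach a constant bottom level and obtain a complete curve $\ov B\to D$. It meets no other vertical divisor, and its intersections with $\xi$ and $\delta$ can be computed in genus $3$. Theorem \ref{thm:ms}(4) gives
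\[
1+\frac{b_D}{\ell}=b\,\frac{\delta\cdot\ov B}{\xi\cdot\ov B}.
\]
The left side does not depend on $B$. By Theorem \ref{thm:tc}, the ratio on the right takes both the values $6$ and $18$. Hence $b=0$. But then $\xi$ has degree zero on every Teichm\"uller curve in $T$ itself, contrary to Theorem \ref{thm:tc}.
\end{proof}

Although a horizontal divisor has trivial canonical class, it has a boundary divisor that does not.

\begin{lemma}\label{lem:R}
Let $X$ be a non-hyperelliptic stratum of genus $g\ge7$, and let $D$ be its horizontal divisor. Then $D$ contains a codimension one boundary stratum $R^\circ$ with two levels, such that:
\begin{enumerate}
\item the top level is a smooth curve of genus $g-1$;
\item the bottom level is rigid, and is either a sphere with a horizontal self-node or two spheres joined by a horizontal node;
\item $R^\circ$ is virtually isomorphic to a non-hyperelliptic stratum of genus $g-1$.
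\end{enumerate}
In particular $K_{R^\circ}\neq0$.
\end{lemma}

\begin{proof}
Suppose first that $m=m_1\ge2$. Choose $\zeta\ne1$ with $\zeta^m=1$. For the bottom level take
\[
\frac{z^m\,dz}{(z-1)(z-\zeta)},
\]
with the two simple poles identified; their residues are opposite. For the top level take a non-hyperelliptic stratum of signature $(m-2,m_2,\dots,m_n)$, attached at $z=\infty$.

If every $m_i$ is $1$, take instead two spheres with the differentials $\pm z\,dz/(z-1)$, joined at $z=1$. Attach them at $z=\infty$ to the two marked regular points of a differential in $\PH(0,0,1^{2g-4})$.

In both cases we obtain a codimension two boundary stratum of a non-hyperelliptic component of $\PH(\mu)$. It satisfies (3) by Theorem \ref{thm:ms}(2). If some $m_i$ is odd, that component is $X$. If all are even, we are in the first case, and the parities of the two levels add. We can then reach $X$ by choosing the parity of the top level. The boundary stratum has a horizontal node, so it lies in $D$ by Lemma \ref{lem:hor}. The last assertion follows from Proposition \ref{prp:K}.
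\end{proof}

\section{Recognizing boundary divisors}\label{sec:bd}

Here we compare the two compactifications of a common cover of two strata. We will need to make the same comparison inside a boundary divisor, so we set it up in slightly greater generality.

Let $P$ be either a stratum, or the open part $D^\circ$ of a horizontal divisor. In the first case $\ov P$ is the multi-scale compactification. In the second case $\ov P$ is the normalization of $D$, and we use the family of curves obtained by normalizing the distinguished node. In both cases $\ov P$ is smooth with normal crossing boundary, and $P$ maps finitely to a moduli space of smooth pointed curves.

For a cover $W$ of $P$, let $\ov W$ be the normalization in $W$ of the coarse space of $\ov P$. It has quotient singularities. For a boundary divisor $D$ of $\ov W$, let $D^\circ$ be the part lying over the smooth locus of the boundary of $\ov P$. Near a point of $D^\circ$, the space $\ov W$ is in a unique way a quotient of a smooth germ by a finite group without reflections. This gives $D^\circ$ an orbifold structure that depends only on the pair $(W\cup D^\circ,D^\circ)$. With this structure, $D^\circ$ is virtually isomorphic to its image in $\ov P$.

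\begin{definition}
A boundary divisor $D$ of $\ov W$ is \emph{visible} if $D^\circ$ maps quasi-finitely to the moduli space of stable pointed curves, and the curves over $D\setminus D^\circ$ have more nodes than those over $D^\circ$. It is \emph{simple} if, in addition, only one component of the curve varies along $D^\circ$.
\end{definition}

The following divisors are simple: horizontal divisors of a stratum; vertical divisors whose top level is connected and whose bottom level is a sphere with three special points; and the divisors of Lemma \ref{lem:R}. Indeed, in each case the pointed curve determines the differential on each level up to scale, and no level can be subdivided without creating a node.

\begin{lemma}\label{lem:vis}
Let $W$ be a cover of both $P_1$ and $P_2$, with compactifications $\ov W_1$ and $\ov W_2$. Let $D_1$ be a visible boundary divisor of $\ov W_1$. Then there is a boundary divisor $D_2$ of $\ov W_2$ such that the identity of $W$ extends to an open embedding $W\cup D_2^\circ\to W\cup D_1^\circ$. If $D_2$ is also visible, this embedding is an isomorphism.
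\end{lemma}

\begin{proof}
The first family of curves defines a map from $\ov W_1$ to a coarse moduli space of stable curves. Let $\pi:\ov W_1\to W^*$ be its Stein factorization. The points of $W\cup D_1^\circ$ are isolated in their fibers, and the fibers of $\pi$ are connected. So $\pi$ identifies $W\cup D_1^\circ$ with an open subset of $W^*$.

By Theorem \ref{thm:fam}(1), the first family also defines a morphism on $\ov W_2$. Since $\ov W_2$ is normal, this morphism lifts to a proper birational morphism $f:\ov W_2\to W^*$. Let $D_2$ be the strict transform of $\pi(D_1)$.

The number of nodes in the first family is constant along $D_2^\circ$. To see this, write a node locally as $xy=a$. The function $a$ has no zero off the boundary, so it vanishes along the whole local branch of $D_2^\circ$. Since $D_1$ is visible, it follows that $f(D_2^\circ)\subset D_1^\circ$.

We now have a birational morphism $W\cup D_2^\circ\to W\cup D_1^\circ$ that contracts no divisor. Its target is $\Q$-factorial, so its exceptional locus has pure codimension one and is therefore empty. Thus it is an open embedding. If $D_2$ is visible, exchanging the two roles gives the inverse.
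\end{proof}

\begin{prop}\label{prp:simple}
In Lemma \ref{lem:vis}, suppose that $D_1$ is simple and that $P_2$ is a stratum of genus $h$. Then $W\cup D_1^\circ=W\cup D_2^\circ$, and one of the following holds.
\begin{enumerate}
\item $D_2$ is horizontal.
\item $D_2$ is vertical, with connected top level of genus at least $h-1$, and $D_2^\circ$ is virtually isomorphic to the stratum parametrizing that top level.
\end{enumerate}
\end{prop}

\begin{proof}
If $D_2$ is horizontal it is visible, and we are done. Suppose that it is vertical. By Lemma \ref{lem:vis}, $D_2^\circ$ is open in $D_1^\circ$. Taking the varying component of the first family, we get a quasi-finite map $F$ from a cover of $D_2^\circ$ to a moduli space of smooth pointed curves. By Theorem \ref{thm:ms}(2), we may take this cover to be a product $B_1\times B_2$ of covers of components of $B^\top$ and $B^\perp$.

If the top level were disconnected, rescaling one of its components would give a nonconstant map $\C^*\to B_1$. This contradicts Theorem \ref{thm:fam}(3), because $F$ is quasi-finite. So the top level is connected and there is no residue condition. The same argument then shows that the bottom level is connected.

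The top level has positive genus, so $\dim B_1>0$. The nonconstant maps $F(\cdot,b)$, for $b\in B_2$, all have the same monodromy. By Theorem \ref{thm:fam}(2) they are equal, and hence $\dim B_2=0$. A projectivized stratum of meromorphic differentials of genus $h'$ with $k$ special points has dimension $2h'+k-3$. So the bottom level is a sphere with three special points. At most two of them are nodes, which gives (2). In particular $D_2$ is visible, and Lemma \ref{lem:vis} gives the equality.
\end{proof}

Until the end of Section \ref{sec:rec}, we let $X$, $Y$ and $V$ be as in Theorem \ref{thm:royden}. Subscripts indicate which covering map is used. By Proposition \ref{prp:K} we have $K_V\ne0$, so $Y$ is not hyperelliptic either. The roles of $X$ and $Y$ are therefore symmetric.

\begin{prop}\label{prp:hor}
Let $U_X\subset\ov V_X$ be the union of $V$ and the open parts of the horizontal divisors, and define $U_Y$ in the same way. The identity of $V$ extends to an isomorphism $U_X\to U_Y$.
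\end{prop}

\begin{proof}
Let $D$ be a horizontal divisor of $\ov V_X$. By Proposition \ref{prp:simple} and symmetry, it suffices to rule out case (2) of that proposition. So suppose that $D^\circ$ is virtually isomorphic to a stratum $T$ of genus at least $6$. By Lemma \ref{lem:hor} we have $K_T=0$, so $T$ is hyperelliptic by Proposition \ref{prp:K}.

Let $W$ be a common cover of $T$ and of the open horizontal divisor of $X$. Apply Proposition \ref{prp:simple} again, now with $P_2=T$ and with $D_1$ lying over the divisor $R^\circ$ of Lemma \ref{lem:R}. We find that $R^\circ$ is virtually isomorphic either to an open horizontal divisor of $T$, or to a stratum of genus at least $5$ whose curves are components of limits of curves in $T$. In the second case that stratum is hyperelliptic. In both cases $K_{R^\circ}=0$, which contradicts Lemma \ref{lem:R}.
\end{proof}

We write $U$ for this common partial compactification.

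\section{Recovering the action of $\GL_2^+(\R)$}\label{sec:gl}

We next show that the two foliations of $V$ agree. Let $A(\omega)$ be the area of $\omega$. Let $\|v\|$ be the Teichm\"uller norm of a tangent vector, that is, the least supremum norm of a Beltrami differential representing it. The following inequality is standard.

\begin{lemma}\label{lem:curv}
Let $(C_t,\omega_t)$ be a holomorphic family of nonzero abelian differentials, and let $v$ be the Kodaira--Spencer class of $\partial/\partial t$. Then
\[
-\frac{\partial^2}{\partial t\,\partial\bar t}\log A(\omega_t)\le\|v\|^2 .
\]
Equality holds along the Teichm\"uller disc of $\omega_t$. If equality holds, then $v$ is represented by a multiple of $\bar\omega_t/\omega_t$.
\end{lemma}

\begin{proof}
Write the derivative of $[\omega_t]$ as $\alpha+\beta$, with $\alpha$ of type $(1,0)$ and $\beta$ of type $(0,1)$. In terms of the Hodge norm, the left side equals
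\[
\frac{|\beta|^2-|\alpha|^2}{A}+\frac{|\langle\alpha,\omega_t\rangle|^2}{A^2}\ \le\ \frac{|\beta|^2}{A}.
\]
Let $\nu$ be the extremal Beltrami differential representing $v$. Up to sign, $\beta$ is the harmonic part of $\nu\omega_t$, so $|\beta|^2\le\|v\|^2A$. If equality holds, then $\nu\omega_t$ is antiholomorphic and has pointwise absolute value $\|v\|\,|\omega_t|$. It is therefore a multiple of $\bar\omega_t$. On the Teichm\"uller disc $[\omega]+t[\bar\omega]$ the area is $(1-|t|^2)A(\omega)$, and equality holds.
\end{proof}

The strata $X$ and $Y$ have the same dimension $N-1$. The class $K+\partial$ is compatible with finite maps ramified only along the boundary. So Theorem \ref{thm:ms}(3) and Proposition \ref{prp:hor} give
\[
N\xi_X=K_U+(U\setminus V)=N\xi_Y\quad\text{on }U.
\]
Fix an even $m>0$ and an isomorphism $\iota:L_X^m\to L_Y^m$ over $U$. Define $f:V\to\R$ by
\[
f=\log A(\omega_X)-\log A(\omega_Y),\qquad\text{where }\iota(\omega_X^m)=\omega_Y^m .
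\]

\begin{prop}\label{prp:leaves}
The two foliations of $V$ coincide, and they induce the same hyperbolic metric on each leaf. The function $f$ is constant along the leaves.
\end{prop}

\begin{proof}
Let $B\to V$ be a Teichm\"uller curve for $X$, and let $v=\partial/\partial t$ for a local coordinate $t$ on $B$. The norm $\|v\|_X$ is the Poincar\'e norm, so $\|v\|_Y\le\|v\|_X$ by Theorem \ref{thm:fam}(3). Lemma \ref{lem:curv} gives
\begin{equation}\label{eq:super}
\frac{\partial^2f}{\partial t\,\partial\bar t}\le-\|v\|_X^2+\|v\|_Y^2\le0 .
\end{equation}

Now consider a cusp of $B$. It lies on no vertical divisor of $\ov V_X$, so near it the complement of $U$ has codimension at least two. Pass to a smooth local branched cover on which the second family of curves extends stably, and let $E_Y$ be the Hodge bundle of that extension. Let $\omega_X$ be a local generator of $L_X$. Over $U$, the element $\iota(\omega_X^m)$ is a section of $L_Y^m\subset\mathrm{Sym}^mE_Y$. By Hartogs' theorem it extends to a holomorphic section of $\mathrm{Sym}^mE_Y$. The area of a holomorphic family of stable differentials grows at most logarithmically, while $A(\omega_X)$ is bounded below. If $t$ is a coordinate centered at the cusp, we obtain
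\[
f\ge-\log\log|t|^{-1}-\text{const}.
\]
Hence $f$ extends to a superharmonic function on the compact curve $\ov B$, and so it is constant on $B$.

Both inequalities in (\ref{eq:super}) are therefore equalities. By Theorem \ref{thm:fam}(3), the second family maps the universal cover of $B$ isometrically onto a Teichm\"uller disc. By Lemma \ref{lem:curv}, this disc is generated at each point by $\omega_Y^2$. So $B$ is a leaf for $Y$, with the same metric. Teichm\"uller curves are dense, and the proposition follows by continuity.
\end{proof}

\begin{lemma}\label{lem:psi}
There is a biholomorphism $\Psi:L_X^\times/\pm1\to L_Y^\times/\pm1$ over $V$ that preserves area and commutes with $\GL_2^+(\R)$.
\end{lemma}

\begin{proof}
The quadratic differential $\omega^2$ is a cotangent vector to Teichm\"uller space. Restricting it to the leaf gives a smooth isomorphism $r_X$ from $L_X^2$ to the cotangent bundle of the foliation. This isomorphism is holomorphic along each leaf, and the norm of $r_X(\omega^2)$ is $A(\omega)$. The same is true of $r_Y$. Define $\Psi$ by
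\[
r_Y(\Psi(\omega)^2)=r_X(\omega^2).
\]
Then $\Psi$ preserves area. Under both $r_X$ and $r_Y$, the conformal matrices act by scaling covectors and the unimodular diagonal matrices act by the geodesic flow of the leaves. These matrices generate $\GL_2^+(\R)$, so $\Psi$ is equivariant.

The ratio $\Psi(\omega)^m/\iota(\omega^m)$ is a continuous function on $V$. Along each leaf it is holomorphic, and it has constant modulus by Proposition \ref{prp:leaves}. So it is constant on each leaf. Since there is a dense leaf, it is constant on $V$. Thus $\Psi$ is holomorphic.
\end{proof}

\section{Reconstructing the differential}\label{sec:rec}

Use $\Psi$ to identify the universal covers of $L_X^\times$ and $L_Y^\times$ with a single space $\U$. Let $\Lambda_X=H_1(S_X,Z_X;\Z)$, and let $p_X:\U\to\mathrm{Hom}(\Lambda_X,\C)$ be the period map. Define $\Lambda_Y$ and $p_Y$ in the same way.

\begin{lemma}\label{lem:lin}
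There is a real linear isomorphism $\Phi:\Lambda_Y\otimes\R\to\Lambda_X\otimes\R$ such that $p_Y(x)=p_X(x)\circ\Phi$ for all $x\in\U$.
\end{lemma}

\begin{proof}
Locally $F=p_Y\circ p_X^{-1}$ is a holomorphic map commuting with $\GL_2^+(\R)$. Differentiate the equivariance along $w\mapsto w+\varepsilon w$ and $w\mapsto w+\varepsilon\bar w$. In period coordinates this gives
\[
\sum_j w_j\,\partial_jF=F,\qquad \sum_j\bar w_j\,\partial_jF=\ov F .
\]
Applying $\partial/\partial\bar w_j$ to the second equation shows that $\partial_jF$ is real. Being holomorphic, it is constant. The first equation then says that $F$ is linear. The identity extends to all of $\U$ by analytic continuation.
\end{proof}

\begin{prop}\label{prp:int}
The map $\Phi$ takes $\Lambda_Y$ onto $\Lambda_X$. It induces an isomorphism $H^1(S_X;\Z)\to H^1(S_Y;\Z)$ that preserves the intersection form.
\end{prop}

\begin{proof}
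Every stratum contains surfaces made of a single horizontal cylinder \cite{KZ2}. Let $x\in\U$ be such a surface for $X$, and let $y$ be the corresponding surface for $Y$. The horocycle orbit of $x$ is periodic, so that of $y$ is too. Hence $y$ is a union of horizontal cylinders. Stretching $x$ vertically leads to a point of $U\setminus V$. By Proposition \ref{prp:hor}, stretching $y$ leads to a curve with exactly one node. So $y$ also has a single cylinder.

Let $c$ be the core curve of $x$, let $h$ be its height, and let $e_1,\dots,e_{N-1}$ be its horizontal saddle connections. Together with one saddle connection crossing the cylinder, the $e_i$ form a basis of $\Lambda_X$. They therefore span
\[
c^\perp=\{e\in\Lambda_X:\langle c,e\rangle=0\}.
\]
Use primes for the same objects on $y$.

Let $O$ be the connected component containing $x$ of the subset of $\U$ on which the imaginary periods are those of $x$. It consists of the surfaces obtained by changing the lengths of the $e_i$ and the twist. Indeed, these surfaces form an open subset, and also a closed one, since a length tending to zero takes us out of the stratum. So the real periods identify $O$ with the cone on which every $e_i$ is positive. Since $\Phi$ is real, $O$ is also the corresponding component for $y$. Comparing the facets of the two cones, we get $\Phi(e_i')=s_ie_i$ with $s_i>0$, after reindexing.

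On $O$ the area equals both $h\sum\int_{e_i}\omega_X$ and $h'\sum\int_{e_i'}\omega_Y$. Hence every $s_i$ equals $s:=h/h'$. We conclude that $\Phi$ takes a primitive sublattice of $\Lambda_Y$ onto $s\,c^\perp$.

The saddle connection $e_1$ appears on both sides of the cylinder of $x$. The parallelogram between its two copies is a cylinder whose core curve $d$ crosses $c$ once. Shearing this cylinder gives a loop in the stratum. The corresponding deck transformation of $\U$ takes $x$ to a one-cylinder surface whose core curve $c_2$ is homologous to $c\pm d$. So $\Phi$ also takes a primitive sublattice onto $s_2\,c_2^\perp$, for some $s_2>0$.

A primitive vector in $c^\perp\cap c_2^\perp$ shows that $s_2=s$. Moreover $c^\perp+c_2^\perp=\Lambda_X$, because $c_2\in c_2^\perp$ and $\langle c,c_2\rangle=\pm1$. Therefore $s\Lambda_X\subset\Phi(\Lambda_Y)$. The symmetric argument, starting at $y$, gives the opposite inclusion.

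The area of $\omega$ is the intersection number of the absolute classes of $\mathrm{Re}\,\omega$ and $\mathrm{Im}\,\omega$. Since $\Psi$ preserves area, the transpose of $\Phi$ preserves the intersection form on relative cohomology. The quotient by the radical of this form is $H^1(S;\R)$. Thus $\Phi/s$ induces an isomorphism $H^1(S_X;\Z)\to H^1(S_Y;\Z)$ that multiplies the intersection form by $s^{-2}$. Both forms are unimodular, so $s=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:royden}]
The map $\Psi$ is defined up to sign. After passing to a cover of $V$, Proposition \ref{prp:int} therefore gives an isomorphism $\varphi$ between the two symplectic local systems $H^1(\,\cdot\,;\Z)$. At each point it takes the line $[\omega_X]$ to the line $[\omega_Y]$.

By the theorem of the fixed part, the Hodge components of $\varphi$ are flat. The component that maps $H^{1,0}$ to $H^{0,1}$ kills $\omega_X$ at every point. The classes $\omega_X$ fill an open subset of $H^1(S_X;\C)$, so this component is zero. Thus $\varphi$ is an isomorphism of polarized integral Hodge structures.

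By the Torelli theorem, at each point of $V$ there is an isomorphism between the two curves inducing $\pm\varphi$. It matches $[\omega_X]$ with $[\omega_Y]$. So $X=Y$, and the two maps agree on coarse spaces. An automorphism of a generic point of $X$ acts on cohomology by $\pm1$, and so it is trivial because $X$ is not hyperelliptic. The two covering maps are therefore isomorphic.
\end{proof}

\section{Quotient groups and the Abel--Jacobi map}\label{sec:aj}

Let $X$ be a non-hyperelliptic stratum of genus at least $7$. Let $\wt X\subset\T(S,Z)$ be the component of its preimage in Teichm\"uller space that contains a chosen base point. Its stabilizer is $G_X$, so $X=\wt X/G_X$.

\begin{theorem}[Calderon--Salter \cite{CS}]\label{thm:cs}
The group $G_X$ is the full stabilizer of $\phi_X$ in $\Mod(S,Z)$.
\end{theorem}

\begin{lemma}\label{lem:G}
Let $G'$ be a finite index subgroup of $G_X$. Then $G'$ contains two independent pseudo-Anosov elements and fixes no nonzero vector of $H^1(S;\Q)$. Its centralizer in the extended mapping class group is trivial.
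\end{lemma}

\begin{proof}
Independent pseudo-Anosov elements are found in the Veech group of a square-tiled surface. The group $G'$ contains a power of the twist about the core curve of any cylinder. These curves span $H_1(S;\Q)$, as one sees on a one-cylinder surface, so there is no fixed vector.

The twist about the boundary of a one-holed torus in $S\setminus Z$ preserves every framing. So an element of the centralizer preserves orientation and fixes all such boundary curves. It then fixes every nonseparating curve, and so it is trivial.
\end{proof}

The composition (\ref{eq:aj}) is the canonical section, and this restricts the monodromy of $X$. The next lemma is a converse.

\begin{lemma}\label{lem:aj}
Let $B$ be a connected smooth quasi-projective variety, and let $\alpha$ map $\pi_1(B)$ onto a finite index subgroup $G'$ of $G_X$ that fixes $Z$ pointwise. Then every $\alpha$-equivariant holomorphic map $u:\wt B\to\T(S,Z)$ from the universal cover has image in $\wt X$.
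\end{lemma}

\begin{proof}
The map $u$ defines an algebraic family of pointed curves over $B$. The line bundles $\mathcal N=K(-\sum m_ip_i)$ give a section $\nu$ of its Jacobian. The framing $\phi_X$ is the same thing as a homotopy class of topological trivializations of $\mathcal N$. It therefore singles out an $r$th root of $\mathcal N$ for every $r\ge1$. Since the monodromy preserves $\phi_X$, these roots form a section $\nu_r$ with $r\nu_r=\nu$. Each $\nu_r$ is algebraic, being a section of a finite \'etale cover of $B$.

The Jacobian has no constant part, by Lemma \ref{lem:G}. Its sections thus form a finitely generated group, by the Lang--N\'eron theorem. As $\nu$ is divisible by every integer, $\nu=0$.

So each curve carries a differential with divisor $\sum m_ip_i$. The framing of this differential is constant on $\wt B$ and is invariant under $G'$. It differs from $\phi_X$ by an invariant class in $H^1(S;\Z)$, and hence equals $\phi_X$. The differentials do not lie in a hyperelliptic stratum, since $G'$ would then commute with an involution. Their parity, when defined, is determined by $\phi_X$. By Theorem \ref{thm:comp} they lie in $X$. So $u(\wt B)\subset h\wt X$ for a mapping class $h$ that preserves $\phi_X$. By Theorem \ref{thm:cs}, $h\wt X=\wt X$.
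\end{proof}

Holomorphic maps are supplied by the following theorem. The existence of a pluriharmonic map to the Weil--Petersson completion is \cite[Theorem 5]{DM2}. The regularity that keeps this map in Teichm\"uller space, and the extension of Siu's argument, are in \cite{DM1}.

\begin{theorem}[Daskalopoulos--Mese]\label{thm:dm}
Let $B$ be a smooth quasi-projective variety, and suppose that the image of $\alpha:\pi_1(B)\to\Mod(S,Z)$ contains two independent pseudo-Anosov elements. Then there is an $\alpha$-equivariant pluriharmonic map $\wt B\to\T(S,Z)$. If it has real rank at least $3$ somewhere, it is holomorphic or antiholomorphic.
\end{theorem}

\begin{corollary}\label{cor:map}
Let $B$, $\alpha$ and $G'$ be as in Lemma \ref{lem:aj}, with $G'$ torsion free. Suppose that there is a smooth map from a three-torus to $B$ on whose fundamental group $\alpha$ is injective. Then $\alpha$ is the monodromy of a holomorphic or antiholomorphic map $B\to\wt X/G'$.
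\end{corollary}

\begin{proof}
Lemma \ref{lem:G} and Theorem \ref{thm:dm} give an equivariant pluriharmonic map. Let $H\cong\Z^3$ be the image of the fundamental group of the torus. The induced map from the torus to $\T(S,Z)/H$ is a homotopy equivalence. Some closed three-form therefore has nonzero pullback, and the rank is at least $3$ somewhere. Now apply Lemma \ref{lem:aj} to $B$ or to its complex conjugate.
\end{proof}

Shearing three disjoint cylinders independently gives a three-torus in $X$ on which $\rho_X$ is injective. A finite cover of this torus lifts to any given cover of $X$.

Let $G_X^\pm$ be the stabilizer of $\phi_X$ in the extended mapping class group. Complex conjugation preserves $X$ and the horizontal vector field. So $G_X^\pm$ contains $G_X$ with index two, and its orientation reversing elements act antiholomorphically on $\wt X$.

\begin{proof}[Proof of Theorem \ref{thm:groups}]
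(1) Let $\theta:G'\to G''$ be the isomorphism. First shrink both groups so that they are torsion free and fix the marked points. Put $X'=\wt X/G'$ and $Y'=\wt Y/G''$. Corollary \ref{cor:map} gives maps $u:X'\to Y'$ and $v:Y'\to X'$ with monodromies $\theta\rho_X$ and $\theta^{-1}\rho_Y$. Conjugating $\theta$ by an element of $G_Y^\pm$, we may assume that $u$ is holomorphic. The maps $vu$ and $uv$ have the same monodromies as the identity maps. By Theorem \ref{thm:fam}(2) they are the identity maps, so $u$ is a biholomorphism.

Theorem \ref{thm:royden} now shows that $X=Y$, and that $u$ comes from an isomorphism of the two families of differentials. The $\theta$-equivariant lift $\wt X\to\wt Y$ of $u$ is then given by a single mapping class $h$, which carries $\phi_X$ to $\phi_Y$. Since the groups act faithfully, $\theta(\gamma)=h\gamma h^{-1}$ for all $\gamma\in G'$.

It remains to undo the shrinking. For $\gamma$ in the original group, the element $\theta(\gamma)^{-1}h\gamma h^{-1}$ centralizes a finite index subgroup of $G_Y$. It is trivial by Lemma \ref{lem:G}.

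(2) There are a cover $X'$ of $X$, a finite index subgroup $G''\subset G_Y$, and an isomorphism $\alpha:\pi_1(X')\to G''$. We may assume that $G''$ and $G'=\rho_X(\pi_1(X'))$ are torsion free and fix the marked points. Put $Y'=\wt Y/G''$. By hypothesis $\pi_1(Y')=G''$.

Corollary \ref{cor:map} gives a map $u:X'\to Y'$ with $u_*=\alpha$, which we may again assume holomorphic. Take a three-torus in $X'$ on which $\rho_X$ is injective. Then $\rho_X\alpha^{-1}$ is injective on its image in $Y'$. So Corollary \ref{cor:map} also gives a map $v:Y'\to\wt X/G'$ with monodromy $\rho_X\alpha^{-1}$.

By Theorem \ref{thm:fam}(2), $vu$ is the covering map $X'\to\wt X/G'$. Since $u_*$ is surjective, $v_*(\pi_1(Y'))=\pi_1(X')$. Hence $v$ lifts to a map $\hat v:Y'\to X'$ with $\hat vu=\mathrm{id}$. The map $u\hat v$ induces the identity on $\pi_1(Y')$, so it is the identity by Theorem \ref{thm:fam}(2). Thus $X'\cong Y'$, and Theorem \ref{thm:royden} gives $X=Y$.
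\end{proof}

\section{Conclusion}\label{sec:con}

Taking $X=Y$ determines all the symmetries of our quotient groups.

\begin{corollary}
Let $X$ be a non-hyperelliptic stratum of genus at least $7$. The abstract commensurator of $G_X$ is $G_X^\pm$, and $\mathrm{Out}(G_X)\cong\Z/2$. When $\rho_X$ is injective, the same holds for $\pi_1(X)$.
\end{corollary}

\begin{proof}
Conjugation maps $G_X^\pm$ to the abstract commensurator. This map is surjective by Theorem \ref{thm:groups}(1) and injective by Lemma \ref{lem:G}. Since $G_X$ is normal in $G_X^\pm$, it follows that $\mathrm{Aut}(G_X)=G_X^\pm$.
\end{proof}

We do not know whether the injectivity hypothesis in Theorem \ref{thm:groups}(2) can be removed. Without it, an isomorphism of fundamental groups need not match the kernels of the two monodromy maps. We still expect holomorphic maps in both directions, but we have no way to show that they are inverse.

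We also have not treated the strata of quadratic differentials studied in \cite{W}. There a cylinder may separate the surface, so a horizontal divisor may be virtually a product. The proof of Proposition \ref{prp:simple} then breaks down, and one would need a version of Proposition \ref{prp:K} for strata with higher order poles. Finally, the bound $g\ge7$ comes from Lemma \ref{lem:three}, and we do not claim that it is sharp.

\end{document}
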